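\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\eps}{\varepsilon}

\title{Extremes of multiplicative walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a random multiplicative function. We find the limit law of the maximum over $\theta$ of $|\sum_{n\le N}f(n)e^{2\pi in\theta}|$ in the three standard models. For completely multiplicative random signs, the maximum divided by $\sqrt{N\log N}$ has an explicit limit which is random and unbounded. This disproves, in that model, a conjecture of Benatar, Nishry and Rodgers. For Steinhaus and squarefree Rademacher functions, the maximum has Gumbel fluctuations.
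\end{abstract}

\section{Introduction}

\subsection{Model}

Give a planar walk the steps $f(1),f(2),\dots$, and make it turn by an additional angle $2\pi\theta$ each time it moves. At time $N$ it stands at
\[
S(\theta)=S_N(\theta)=\sum_{n\le N}f(n)e(n\theta),\qquad e(x)=e^{2\pi ix}.
\]
Normand and Vir\'ag \cite{NV} studied these coupled walks when the steps are independent. Two walks then decouple when their angles differ by about $1/N$. There are thus about $N$ independent walks, and the best one should reach distance $\sqrt{N\log N}$.

We ask how far the best walk goes when the steps are multiplicative, so that only prime times bring new randomness. For two of the usual models, the prediction above is correct down to the fluctuations. For the third, it fails at leading order: with probability about $0.28$, a walk with a rational angle goes farther by a constant factor.

\subsection{Notation and results}

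The letter $p$ denotes a prime, and the $f(p)$ are independent. The models are the following.
\begin{itemize}
\item[(S)] Steinhaus: $f(p)$ is uniform on the unit circle and $f$ is completely multiplicative.
\item[(R)] Squarefree Rademacher: $f(p)$ is uniform on $\{\pm1\}$, and $f$ is multiplicative and supported on squarefree integers.
\item[(C)] Completely multiplicative signs: $f(p)$ is uniform on $\{\pm1\}$ and $f$ is completely multiplicative.
\end{itemize}
Our main result concerns the last one. Let
\[
\kappa=\frac{(3+\sqrt2)(7+2\sqrt3)}{40}\prod_p\Big(1-\frac1p\Big)^2\Big(1+\frac2p\Big)=0.331\ldots
\]

\begin{thm}\label{th:C}
In model (C),
\[
\lim_{N\to\infty}\P\Big(\max_\theta|S_N(\theta)|^2\le\lambda N\log N\Big)=
\begin{cases}0&\text{if }\lambda<1,\\ e^{-\kappa/\lambda}&\text{if }\lambda>1.\end{cases}
\]
\end{thm}

Write $L=\log N$. Informally, $S(r/q)$ contains a term of size $q^{-1/2}|\sum_{n\le N}f(n)\chi(n)|$ for each primitive real character $\chi$ modulo $q$. Since $f\chi$ is nonnegative on the squares, the last sum has a heavy tail: it reaches $\sqrt NL^{3/2}$ with probability about $L^{-2}$. There are about $L^2$ real characters with $q\approx L^2$, and a successful one produces a value of order $\sqrt{NL}$.

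In the other two models the rational angles are harmless, and we obtain a finer result.

\begin{thm}\label{th:G}
Let $(\sigma^2,\ell)=(1,1)$ in model (S) and $(\sigma^2,\ell)=(6/\pi^2,1/2)$ in model (R). For every $x\in\R$,
\[
\lim_{N\to\infty}\P\Big(\max_\theta\frac{|S_N(\theta)|^2}{\sigma^2N}\le\log N+\frac12\log\log N+\frac12\log\frac{\pi\ell^2}{3}+x\Big)=\exp(-e^{-x}).
\]
\end{thm}

We fix some more notation.
\begin{itemize}
\item $N$ is large, $y=\exp(L^{3/4})$ and $G=\lceil L^3\rceil$. The \emph{grid} is the set of multiples of $1/(NG)$ modulo $1$.
\item $P(n)$ and $p(n)$ are the largest and smallest prime factors of $n$, with $P(1)=1$ and $p(1)=\infty$. The number of distinct prime factors is $\omega(n)$, the $k$-fold divisor function is $\tau_k$, and $\tau=\tau_2$.
\item $\|\alpha\|$ is the distance to the nearest integer, and $\|X\|_\nu=(\E|X|^\nu)^{1/\nu}$.
\item $u\ll v$ means $u=O(v)$, and $c,C$ are positive constants which may change from line to line. An event has \emph{overwhelming probability} if its complement has probability $O(N^{-j})$ for every $j$, uniformly in the parameters involved.
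\end{itemize}

\subsection{Motivation from Number Theory}

For independent signs, Salem and Zygmund \cite{SZ} showed that the maximum has order $\sqrt{N\log N}$, and Hal\'asz \cite{Hal} that it is asymptotic to this quantity. The corresponding question for the Liouville function is out of reach. This led Benatar, Nishry and Rodgers \cite{BNR} to models (S) and (C); note that (C) is the model which they call Rademacher. They proved that, with probability tending to one,
\[
(L/\log L)^{1/6}\le N^{-1/2}\max_\theta|S_N(\theta)|\le\exp\big(3\sqrt{L\log L}\big),
\]
and conjectured in \cite[Section 1.4]{BNR} that the middle term is asymptotic to $\sqrt L$ in probability.

Hardy \cite{Hardy} then obtained the lower bound $c\sqrt L$ in models (S) and (R). In model (S), he also obtained the upper bound $L^{7/4+\eps}$ for the part of the sum with $P(n)\ge N^{0.8}$. For a fixed Diophantine angle, a central limit theorem is due to Soundararajan and Xu \cite{SX}.

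Theorem \ref{th:C} shows that the conjecture is false in model (C), and gives the correct statement. Theorem \ref{th:G} identifies, in the other models, the next two terms and the limit law. Both theorems are statements in distribution, and we make no almost sure claim.

\section{Techniques}

\subsection{Outline of the article}

We take from \cite{NV} the following idea, which builds on \cite{Ch,SV}. In Lindeberg's replacement method, the derivatives of the test function vanish outside the rare event under study. The error therefore carries the small probability of that event, and one obtains sharp moderate deviations at several angles at once.

We apply this idea to the martingale obtained by revealing the primes in increasing order, a decomposition used in \cite{Harper,SX}. The present section gives the replacement lemma, and estimates for the conditional covariances of this martingale. In Section \ref{sec:G}, we remove the integers without a large prime factor by a recursion on a tree, treat the angles close to rationals, and prove Theorem \ref{th:G}. In Section \ref{sec:C}, we isolate the contribution of the squares and prove Theorem \ref{th:C}.

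\subsection{An invariance principle for martingales}

The device of completing the variance by an independent Gaussian variable is classical, see \cite{Bo}.

\begin{lemma}\label{lem:inv}
Let $\xi_1,\dots,\xi_n$ be martingale differences in $\R^d$, with conditional covariances $\Gamma_i$. Assume that $|\xi_i|\le\delta_i$ and $\sum\Gamma_i\le\Gamma$, where $\delta_i$ and $\Gamma$ are deterministic, and that
\begin{equation}\label{eq:subg}
\E\big(e^{\langle v,\xi_i\rangle}\mid\mathcal F_{i-1}\big)\le e^{\langle v,\Gamma_iv\rangle/2},\qquad v\in\R^d.
\end{equation}
Let $g$ be smooth and bounded, with bounded derivatives. Suppose that $\|D^3g(x)\|\le B\sum_{v\in\mathcal V}e^{\langle v,x\rangle}$, where $\mathcal V$ is a finite set of vectors with $|v|\delta_i\le1$ for all $i$. Then, for an independent standard Gaussian vector $\gamma$,
\[
\Big|\E g\Big(\sum\xi_i+\big(\Gamma-\textstyle\sum\Gamma_i\big)^{1/2}\gamma\Big)-\E g(\Gamma^{1/2}\gamma)\Big|\le CB\displaystyle\sum_i\delta_i^3\sum_{v\in\mathcal V}e^{\langle v,\Gamma v\rangle/2},
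\]
with $C$ absolute.
\end{lemma}

\begin{proof}
Let $U_i=\sum_{j<i}\xi_j+(\Gamma-\sum_{j\le i}\Gamma_j)^{1/2}\gamma$ and $\xi_i'=\Gamma_i^{1/2}\gamma'$, with $\gamma'$ an independent copy of $\gamma$. The difference telescopes into $\sum_i\E(g(U_i+\xi_i)-g(U_i+\xi'_i))$. Given $\mathcal F_{i-1}$, the vectors $\xi_i$ and $\xi_i'$ are independent of $U_i$ and have the same first two moments. Both satisfy $\E(|\xi|^3e^{|\langle v,\xi\rangle|}\mid\mathcal F_{i-1})\le C\delta_i^3$, because $\operatorname{tr}\Gamma_i\le\delta_i^2$. By Taylor's formula, the $i$-th term is at most $CB\delta_i^3\sum_v\E e^{\langle v,U_i\rangle}$ in modulus. Finally, \eqref{eq:subg} gives $\E e^{\langle v,U_i\rangle}\le e^{\langle v,\Gamma v\rangle/2}$.
\end{proof}

\subsection{Some inequalities}

We use freely that $\tau_j\tau_k\le\tau_{jk}$, that $\sum_{n\le x}\tau_k(n)/n\le(1+\log x)^k$, and the Siegel--Walfisz theorem. We also need four standard facts.

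First, by \cite[Theorem III.5.1]{Te},
\begin{equation}\label{eq:smooth}
\#\{n\le x:P(n)\le z\}\ll x\exp\Big(-\frac{\log x}{2\log z}\Big),\qquad x\ge z\ge2.
\end{equation}
Second, by Bernstein's inequality, the maximum modulus of a trigonometric polynomial of degree $N$ is at most $1+O(L^{-3})$ times its maximum on the grid.

Third, if a $C^1$ process on an interval $I$ satisfies $\|X(t)\|_2\le\alpha$ and $|I|\,\|X'(t)\|_2\le\beta$, then integrating the derivative of $|X|^2$ gives
\begin{equation}\label{eq:sob}
\E\sup_I|X|^2\le\alpha^2+2\alpha\beta.
\end{equation}

Fourth, let $\xi_i$ be complex martingale differences with predictable bounds $|\xi_i|\le b_i$, and let $V=\sum b_i^2\le N^2$. The Azuma--Hoeffding supermartingale gives $\P(|\sum\xi_i|^2>x,\,V\le v)\le4e^{-x/4v}$. Letting $v$ run over powers of two, we get
\begin{equation}\label{eq:azuma}
\P\Big(\big|\textstyle\sum\xi_i\big|^2>t(1+V)\Big)\ll Le^{-t/8}.
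\end{equation}

To treat the three models together, write $n=m\,d(n)^2$ with $m$ squarefree. For $f$ of type (C), let $f_D(n)=f(n)\mathbf 1_{d(n)\le D}$. Thus $f_1$ is of type (R). We call \emph{admissible} the functions $f_D$ with $1\le D\le y^{1/100}$, as well as the Steinhaus function, for which we set $D=1$. \emph{Until Section \ref{sec:C}, $f$ denotes an admissible function.}

\begin{lemma}\label{lem:mom}
For an integer $\nu\ge2$ and finitely many coefficients indexed by coprime pairs,
\[
\Big\|\sum_{(a,b)=1}c(a,b)f(a)\overline{f(b)}\Big\|_\nu^2\le D^2\sum_{(a,b)=1}\tau_{8\nu}(ab)|c(a,b)|^2.
\]
\end{lemma}

\begin{proof}
If $\E(Y\mid X)=0$, then $\|X+Y\|_\nu^2\le\|X\|_\nu^2+(\nu-1)\|Y\|_\nu^2$, as in \cite{Rio}. Indeed, $t\mapsto\|X+tY\|_\nu^2$ has derivative zero at $0$, and second derivative at most $2(\nu-1)\|Y\|_\nu^2$.

In model (S), expand the sum as $F=\sum_{j\in\mathbb Z}f(p)^jF_j$, with $F_j$ independent of $f(p)$. Then
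\[
\|F\|_\nu^2\le\|F_0\|_\nu^2+\nu\Big(\sum_{j\ne0}\|F_j\|_\nu\Big)^2\le\|F_0\|_\nu^2+\sum_{j\ne0}4\nu j^2\|F_j\|_\nu^2.
\]
As $4\nu j^2\le\tau_{4\nu}(p^{|j|})$, induction over the primes gives the bound with $\tau_{4\nu}$. The same argument applies to $f_1$ after collecting the pairs with the same product, which costs a factor $\tau(ab)$ by Cauchy--Schwarz. For $f_D$, split the sum according to the at most $D^2$ values of $(d(a),d(b))$, and apply the case of $f_1$ to each piece.
\end{proof}

We often take $\nu=\nu_0:=\lceil L^{3/10}\rceil$. Since $L^{C\nu_0^2}=y^{o(1)}$, Markov's inequality shows that for fixed $\delta>0$,
\begin{equation}\label{eq:wop}
\|X\|_{\nu_0}\le BL^{C\nu_0^2}\quad\Longrightarrow\quad|X|\le By^\delta\text{ with overwhelming probability.}
\end{equation}

\subsection{Height of an angle}

Define the \emph{height} $H(\alpha)=\min_{q\ge1}\max(q,N\|q\alpha\|)$. It lies in $[1,\sqrt N]$ by Dirichlet's theorem. For a nonzero integer $a$,
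\begin{equation}\label{eq:H}
\frac{H(\alpha)}{|a|}\le H(a\alpha)\le|a|H(\alpha),\qquad H(\alpha+\alpha')\le2H(\alpha)H(\alpha'),\qquad H(t/N)\le\max(1,|t|).
\end{equation}
At most $3Gh^2$ grid points, and at most $3h^2$ multiples of $1/N$ modulo $1$, have height at most $h$.

\begin{lemma}\label{lem:vino}
Let $H=H(\alpha)$, let $X,Y\ge1$ with $XY\ll N$, and let $I\subset[1,N]$ be an interval. Then
\begin{align}
\sum_{1\le h\le X}\min(Y,\|h\alpha\|^{-1})&\ll L\,(N/H+X+Y),\label{eq:v1}\\
\sum_{1\le h\le X}\tau(h)\min(Y,\|h\alpha\|^{-1})&\ll L^2N^{1/2}(N/H+X+Y)^{1/2},\label{eq:v2}\\
\sum_{p\in I}e(p\alpha)&\ll L^4NH^{-1/3}.\label{eq:v3}
\end{align}
\end{lemma}

\begin{proof}
There is a reduced fraction $r/q$ with $q\le2N/H$ and $|q\alpha-r|\le H/2N$. The definition of $H$ forces $q\ge H$. The classical bounds for the first and third sums are $L(XY/q+X+Y+q)$ and $L^4(Nq^{-1/2}+N^{4/5}+\sqrt{Nq})$, see \cite[Chapter 13]{IK}. They give \eqref{eq:v1} and \eqref{eq:v3}, and \eqref{eq:v2} follows from \eqref{eq:v1} by Cauchy--Schwarz.
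\end{proof}

\subsection{Conditional covariances}

\subsubsection{Setting}

For $l\le N$, let
\[
S^{[l]}(\theta)=\sum_{m\le N/l,\ P(m)<p(l)}f(m)e(lm\theta),\qquad M(\theta)=\sum_{y<p\le N}f(p)S^{[p]}(\theta).
\]
The sum $M$ is a martingale, since $S^{[p]}$ only involves primes below $p$. Its real linear combinations over several angles satisfy \eqref{eq:subg}. Indeed, $\E e^{\Re(wf(p))}$ is at most $e^{|w|^2/4}$ in the Steinhaus case, and at most $e^{(\Re w)^2/2}$ for signs.

For a set $\cL$ of integers, define
\[
\cC_\cL(\theta,\theta')=\sum_{l\in\cL}S^{[l]}(\theta)\overline{S^{[l]}(\theta')},\qquad V_\cL(\theta)=\cC_\cL(\theta,\theta).
\]
We drop the index when $\cL$ is the set of primes in $(y,N]$. Expand the product and write its two variables as $ga$ and $gb$, with $(a,b)=1$. This gives
\[
\cC_\cL(\theta,\theta')=\sum_{(a,b)=1}K(a,b)f(a)\overline{f(b)},\qquad K(a,b)=\sum_g|f(ga)f(gb)|\,k(g,a,b),
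\]
where $k(g,a,b)$ is the sum of $e(lg(a\theta-b\theta'))$ over the $l\in\cL$ with $l\le N/(g\max(a,b))$ and $p(l)>P(gab)$. The coefficients $K(a,b)$ are deterministic, and $|K(a,b)|\le2LN/\sqrt{ab}$.

Given $R\ge1$, call a coprime pair \emph{resonant} if $\max(a,b)\le R$ and $H(a\theta-b\theta')\le R^{10}$.

\subsubsection{The nonresonant part}

\begin{lemma}\label{lem:cov}
Let $\cL$ be the set of primes in $(\Lambda,N]$, or any set of integers in $(\Lambda,N^{2/3}]$. If $1\le R\le\min(\Lambda,H(\theta),N^{1/10})$, then
\[
\Big\|\sum_{(a,b)\ \mathrm{nonresonant}}K(a,b)f(a)\overline{f(b)}\Big\|_\nu\le DNL^{C\nu^2}R^{-1/8}.
\]
In particular, for $\theta'=\theta$,
\begin{equation}\label{eq:var}
\|V_\cL(\theta)-K(1,1)\|_\nu\le DNL^{C\nu^2}\min(\Lambda,H(\theta))^{-1/96}.
\end{equation}
\end{lemma}

\begin{proof}
The trivial bound on $K$ gives $\sum\tau_{8\nu}(ab)^2|K(a,b)|^2\le N^2L^{C\nu^2}$. By Lemma \ref{lem:mom} and Cauchy--Schwarz, it is enough to prove
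\begin{equation}\label{eq:L2}
\sum_{\mathrm{nonresonant}}|K(a,b)|^2\ll L^CN^2R^{-1/2}.
\end{equation}
At the cost of a power of $L$, we restrict to $\max(a,b)\in[Y,2Y)$ and $g\in[Z,2Z)$, where $Y,Z$ are powers of two. Then $l\le X:=N/(YZ)$, so we may assume $X>\Lambda\ge R$.

We first remove the constraints on $l$ by the Rademacher--Menshov device. Consider the sets $B=\{l\in\cL:\ l\le X,\ l\in I,\ p(l)\in I'\}$, indexed by pairs $I,I'$ of dyadic intervals of length between $1$ and $N$. Each $l$ lies in $O(L^2)$ of them, and the range of summation in $k(g,a,b)$ is a disjoint union of $O(L^2)$ of them. With $\alpha=a\theta-b\theta'$, the restricted coefficient therefore satisfies
\[
|K(a,b)|^2\ll L^2Z\sum_{Z\le g<2Z}\Phi(g\alpha),\qquad\Phi(x)=\sum_B\Big|\sum_{l\in B}e(lx)\Big|^2=\sum_{|h|<X}c_he(hx),
\]
where $0\le c_h\ll L^2X$. There are three cases.
\begin{enumerate}
\item Suppose $Y>R/2$. As $\Phi\ge0$, we may extend the sum to all $a,b<2Y$. Sum the geometric series in $a$, bound the sum over $b$ trivially, and put $n=|h|g$. By \eqref{eq:v2}, the total is
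\[
\ll L^4XYZ\Big(YZ+\sum_{n\le2N/Y}\tau(n)\min(Y,\|n\theta\|^{-1})\Big)\ll L^6N^2R^{-1/2}.
\]
\item Suppose $Y\le R/2$ and $Z>R$. Nonresonance now means $H(\alpha)>R^{10}$. Sum the geometric series in $g$ and use \eqref{eq:v1}. The $O(Y^2)$ pairs contribute
\[
\ll L^5XY^2Z\,(NR^{-10}+X+Z)\ll L^5N^2/R.
\]
\item Suppose $Y\le R/2$ and $Z\le R$. If $\cL\subset[1,N^{2/3}]$, the total is trivially $O(R^4N^{4/3})=O(N^2/R)$. For primes, we have $H(g\alpha)\ge R^9/2$, so $k(g,a,b)\ll L^4NR^{-3}$ by \eqref{eq:v3}. The total is then $O(L^8N^2R^{-2})$.
\end{enumerate}
This proves \eqref{eq:L2}. For \eqref{eq:var}, take $R=\min(\Lambda,H(\theta))^{1/12}$. By \eqref{eq:H}, the only resonant pair is $(1,1)$.
\end{proof}

\section{Walks with Steinhaus or squarefree increments}\label{sec:G}

\subsection{A recursion on a tree}

We first show that the walk is uniformly close to the martingale.

\begin{prop}\label{prop:tree}
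For every admissible $f$, $\E\max_\theta|S(\theta)-M(\theta)|\ll\sqrt N\exp(-cL^{1/4})$.
\end{prop}

\begin{proof}
We begin in models (S) and (R), and prove the same bound for
\[
S^\flat(\theta)=\sum_{n\le N,\ P(n)\le y'}f(n)e(n\theta),\qquad\text{where } y'\le y^2.
\]
It is enough to work on the grid.
\begin{enumerate}
\item Make the integers $l\le N$ with $P(l)\le y'$ into a tree rooted at $1$, the children of $l$ being the $lp^j$ with $p<p(l)$ and $j\ge1$. Attach $S^\flat$ to the root and $S^{[l]}$ to the other vertices. Sorting by the largest prime factor gives
\[
S^{[l]}(\theta)=e(l\theta)+\sum_{p<p(l)}\sum_{j\ge1}f(p^j)S^{[lp^j]}(\theta),
\]
and likewise at the root. The $p$-th term is a martingale difference, bounded by the predictable quantity $\sum_j|S^{[lp^j]}|$. Apply \eqref{eq:azuma} with $t=L^{3/2}$, and Cauchy--Schwarz in $j$. With overwhelming probability, at all vertices and all grid points,
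\[
|S^{[l]}|^2\le L^3\Big(1+\sum_{l'\text{ child of }l}|S^{[l']}|^2\Big).
\]
The exceptional event is negligible, since $|S^\flat|\le N$.

\item Iterate from the root, and stop on each branch as soon as $l>\Lambda:=\exp(L^{9/10})$. Only $N^{o(1)}$ vertices are visited, and each has weight $L^{3\omega(l)}=N^{o(1)}$. At the final vertices with $l>N^{2/3}$, we use $|S^{[l]}|\le N^{1/3}$. Split the other final vertices into sets $\cL_z$, according to the power of two $z$ such that $z/2<p(l)\le z$. Put $v=v(z)=L/\log z\ge L^{1/4}/3$.

If $l\in\cL_z$, its parent is at most $\Lambda$ and has all its prime factors above $\sqrt z$. Hence $\omega(l)\le1+2vL^{-1/10}$, and $L^{3\omega(l)}=e^{o(v)}$. Therefore
\begin{equation}\label{eq:tree}
|S^\flat(\theta)|^2\le N^{2/3+o(1)}+\sum_ze^{o(v)}V_{\cL_z}(\theta).
\end{equation}

\item Take $\nu=\lceil L^{1/9}\rceil$, so that $L^{C\nu^2}=e^{o(v)}$. For $l\in\cL_z$, Lemma \ref{lem:mom}, Cauchy--Schwarz and \eqref{eq:smooth} give $\|S^{[l]}\|_{2\nu}^2\le(N/l)e^{-v/12+o(v)}$. Thus $\|V_{\cL_z}\|_\nu\le Ne^{-v/12+o(v)}$. Here $K(1,1)=\E V_{\cL_z}$, so the geometric mean of this bound and \eqref{eq:var} yields
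\[
\|V_{\cL_z}(\theta)-\E V_{\cL_z}(\theta)\|_\nu\le Ne^{-v/24+o(v)}\min(\Lambda,H(\theta))^{-1/192}.
\]
The sum of $\min(\Lambda,H(\theta))^{-\nu/192}$ over the grid is $O(G)$, because $\Lambda^{\nu/192}\ge N$. Hence $\E\max_\theta V_{\cL_z}(\theta)\le Ne^{-v/25}$, and \eqref{eq:tree} gives the bound for $S^\flat$.

\item For $f_D$, we have
\[
S(\theta)-M(\theta)=\sum_{d\le D}\ \sum_{m\le N/d^2,\ P(m)\le y}f_1(m)e(md^2\theta).
\]
Apply the above with $\lfloor N/d^2\rfloor$ in place of $N$, and sum over $d$. In model (S), there remain the $O(N/y)$ integers with $P(n)>y$ and $P(n)^2\mid n$. By Lemma \ref{lem:mom} and Cauchy--Schwarz, their sum has $\nu_0$-norm at most $\sqrt NL^{C\nu_0^2}y^{-1/4}$, and \eqref{eq:wop} concludes.\qedhere
\end{enumerate}
\end{proof}

\subsection{Angles close to rationals}

\begin{lemma}\label{lem:mid}
Let $A$ be a large enough constant, $L^A\le h\le y^{31}$ and $D\le h^{1/6000}$. With probability $1-O(L^{-2})$, we have $|M(\theta)|^2\le NL^{0.9}$ at all grid points with $h<H(\theta)\le2h$.
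\end{lemma}

\begin{proof}
There are $O(Gh^2)$ such points. At each of them, $K(1,1)\le N$, and \eqref{eq:var} with $\nu=18000$ gives $\P(V(\theta)>2N)\le L^Ch^{-3}$. When $V(\theta)\le2N$, apply \eqref{eq:azuma} with $t=L^{0.9}/3$. A union bound concludes.
\end{proof}

At smaller heights, this union bound is too expensive. The remedy is Hardy's observation \cite{Hardy} that $V$ hardly depends on the numerator of the nearby fraction.

\begin{prop}\label{prop:major}
In models (S) and (R), fix $A\ge1$ and let $\Theta$ be a set of at most $L^A$ angles of height at most $L^A$. Then $\E\max_\Theta|S|\ll\sqrt NL^{0.49}$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:tree}, we may replace $S$ by $M$. Write $\theta=r/q+t/N$, with $(r,q)=1$ and $q,|t|\le L^A$. The angles with $q,|t|\le L^{0.1}$ are covered by $O(L^{0.3})$ intervals of length $1/N$. On their union, $\E\max|M|^2\ll NL^{0.3}$ by \eqref{eq:sob}. We remove them from $\Theta$, and claim that then
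\begin{equation}\label{eq:maxV}
\E\max_\Theta V\ll NL^{0.96}.
\end{equation}
This suffices. Indeed, by \eqref{eq:azuma}, $|M|^2\le L^{0.01}(1+V)$ on $\Theta$, outside an event of probability $O(\exp(-cL^{0.01}))$. That event is negligible by Cauchy--Schwarz, as $\E\max_\Theta|M|^2\le NL^A$.
\begin{enumerate}
\item For $a\ne b$, the sum $k(g,a,b)$ runs over the primes between $x_1=\max(y,P(gab))$ and $x_2=N/(g\max(a,b))$. Put $h=g(a-b)$, so that $|h|x_2\le N$. If $x_1<x_2$, Siegel--Walfisz and partial summation give
\[
k(g,a,b)=\frac{c_q(h)}{\varphi(q)}J(t)+O\big(x_2e^{-L^{1/3}}\big),\qquad J(t)=\int_{x_1}^{x_2}\frac{e(xht/N)}{\log x}\,dx,
\]
where $c_q$ is Ramanujan's sum. By Lemma \ref{lem:mom}, the error terms contribute $o(N)$ to \eqref{eq:maxV}. Let $K_q(a,b;t)$ be the coefficient formed from the main terms, and let
\[
X_q(t)=\sum_{(a,b)=1,\ a\ne b}K_q(a,b;t)f(a)\overline{f(b)}.
\]
This does not depend on $r$. Integration by parts shows that
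\[
\Big(1+\frac{|t||a-b|}{\max(a,b)}\Big)|J(t)|+(1+|t|)|J'(t)|\ll\frac{x_2}{\log x_1}.
\]
Moreover $|c_q(h)|\le(q,g)(q,a-b)$. Splitting $\log P(g)$ dyadically and using Mertens' formula gives $\sum_{g\le N}(q,g)/(g\log2P(g))\ll\tau(q)\log L$. Hence, for $1\le T\le1+|t|\le2T$,
\[
|K_q|\le NL^{o(1)}w_T,\quad T|\partial_tK_q|\le NL^{o(1)}w_1,\quad\text{where }w_T(a,b)=\frac{(q,a-b)}{q(a+b+T|a-b|)}.
\]

\item Let $\Sigma_T$ be the sum of $w_T(a,b)w_T(a',b')$ over those coprime pairs $a\ne b$ and $a'\ne b'$ in $[1,N]$ for which $f(a)\overline{f(b)}$ and $f(a')\overline{f(b')}$ are not orthogonal. We show below that
\begin{equation}\label{eq:Sigma}
\Sigma_T\le L^{o(1)}\Big(\frac Lq+\frac{L^2}{q^2T^2}\Big).
\end{equation}
Then \eqref{eq:sob} gives
\[
\E\sup_{T\le1+|t|\le2T}|X_q(t)|^2\le N^2L^{o(1)}\Big(\frac{L^{3/2}}q+\frac{L^2}{q^2T}\Big).
\]
Sum over $q\le L^A$ and powers of two $T\le2L^A$ with $qT\ge L^{0.1}/2$. The total is at most $N^2L^{1.9+o(1)}$, which proves \eqref{eq:maxV}.

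In model (S), only $(a',b')=(a,b)$ contributes to $\Sigma_T$, and \eqref{eq:Sigma} follows from
\begin{equation}\label{eq:diag}
\sum_{a\ne b}w_T(a,b)^2\le2\sum_{a\le N}\frac1{a^2q^2}\sum_{1\le j<a}(q,j)^2\ll\frac{\tau(q)L}q.
\end{equation}

\item In model (R), the condition is that $ab=a'b'$ is squarefree. Thus
\[
a=n_1n_2,\quad b=n_3n_4,\quad a'=n_1n_3,\quad b'=n_2n_4,
\]
with pairwise coprime $n_i$. Put $E=L^{8A+32}$, and let $\Delta(a)$ count the divisors of $a$ up to $E$. By symmetry and $2ww'\le w^2+w'^2$, the terms with $\min(n_1n_4,n_2n_3)\le E$ contribute at most $2\sum w_T(a,b)^2\Delta(a)\Delta(b)$.

For every fixed $j$, expanding the power gives $\sum_{a\le N}\Delta(a)^j/a\ll L\sum_{n\le E^j}\tau(n)^j/n=L^{1+o(1)}$. Since $w_T^2\le1/(ab)$, the pairs with $\Delta(a)\Delta(b)>L^\eps$ contribute $O(L^{-A})$, for any fixed $\eps>0$. The other pairs are handled by \eqref{eq:diag}.

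\item Suppose finally that $n_1n_4>E$ and $n_2n_3>E$. Write
\[
w_T(a,b)=\frac{(q,a-b)}q\,\frac{\psi(a/b)}{\sqrt{ab}},\qquad\psi(x)=\frac{\sqrt x}{1+x+T|1-x|}.
\]
The terms where $a/b$ or $a'/b'$ lies outside $[E^{-1/4},E^{1/4}]$ contribute $O(E^{-1/8}L^4)=O(L^{-A})$. For the others, $n_1/n_4$ and $n_2/n_3$ lie in that interval, so every $n_i$ is at least $E^{3/8}\ge2qT$. Cover these quadruples by disjoint cubes of side $q$. Since $\log\psi$ is $O(T)$-Lipschitz in $\log x$, the weight $\psi(a/b)\psi(a'/b')/(n_1n_2n_3n_4)$ varies by a bounded factor on each cube.

Let $d,d'$ divide $q$, with $d\mid a-b$ and $d'\mid a'-b'$. The $n_i$ are then prime to $dd'$, and $n_2^2\equiv n_3^2$ modulo $(d,d')$. Furthermore, $n_1$ is determined modulo $[d,d']$ by the other variables. So this occurs for a proportion $O(\tau(q)/(dd'))$ of a cube. Summing over $d,d'$, we find that $(q,a-b)(q,a'-b')$ has sum $O(\tau(q)^3q^4)$ over the pairwise coprime quadruples of a cube.

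We may thus compare with an integral, in the logarithms of $a/b$, $a'/b'$, $n_3$ and $n_4$. The remaining terms contribute at most
\[
\frac{L^{2+o(1)}}{q^2}\Big(\int_0^\infty\psi(x)\frac{dx}x\Big)^2\le\frac{L^{2+o(1)}}{q^2T^2}.
\]
This proves \eqref{eq:Sigma}.\qedhere
\end{enumerate}
\end{proof}

\subsection{Angular correlations}

In the rest of this section, $f$ is of type (S), of type (R), or equal to $f_D$ with $D=y^{1/100}$. In the last case we set $(\sigma^2,\ell)=(1,1/2)$. By conjugation, only $\theta\in[0,\ell]$ matters. Put
\[
\tM=\frac M{\sigma\sqrt N},\qquad\widetilde\cC=\frac{\cC}{\sigma^2N},\qquad\Psi(t)=\int_0^1e(tx)\,dx,\qquad\eta=\exp(-L^{1/5}).
\]
For unit complex numbers $\zeta,\zeta'$, the total conditional covariance of $\Re(\bar\zeta\tM(\theta))$ and $\Re(\bar\zeta'\tM(\theta'))$ is $\frac12\Re(\bar\zeta\zeta'\widetilde\cC(\theta,\theta'))$ in model (S). For real $f$, one adds $\frac12\Re(\bar\zeta\bar\zeta'\widetilde\cC(\theta,-\theta'))$.

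For $0\le j<\ell N$, the $j$-th \emph{cell} is $[j/N,(j+1)/N]$. It is \emph{generic} if $H(j/N)>y^{30}$, which holds for all but $N^{o(1)}$ cells. Let $\Theta_*$ be the set of grid points in generic cells. They have height at least $y^{30}/2$, while the other grid points of $[0,\ell]$ have height at most $2y^{30}$.

Two cells $j,j'$ are \emph{linked} if $H((aj\pm bj')/N)\le y^{12}$ for some sign and some $1\le a,b\le y$. Each cell is linked to at most $6y^{27}=N^{o(1)}$ cells.

\begin{lemma}\label{lem:ang}
Fix $\eps\in(0,1)$. There is $c_\eps\in(0,1)$ such that, with overwhelming probability, the following hold for all $\theta,\theta'\in\Theta_*$.
\begin{enumerate}
\item $|S^{[p]}(\theta)|^2\le Ny^{1/20}/p$ for all $p>y$.
\item If $\theta,\theta'$ lie in the same cell, then $\widetilde\cC(\theta,\theta')=\Psi(N(\theta-\theta'))+O(\eta^2)$ and $\widetilde\cC(\theta,-\theta')=O(\eta^2)$.
\item If they lie in unlinked cells, then $\widetilde\cC(\theta,\pm\theta')=O(\eta^2)$.
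\item If $\|\theta-\theta'\|\ge\eps/N$, then $|\widetilde\cC(\theta,\theta')|+\mathbf 1_{f\ \mathrm{real}}\,|\widetilde\cC(\theta,-\theta')|\le1-c_\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first point follows from Lemma \ref{lem:mom} and \eqref{eq:wop}. By Lemma \ref{lem:cov} with $R=y$ and \eqref{eq:wop}, the nonresonant parts of $\widetilde\cC(\theta,\pm\theta')$ are $O(y^{-1/10})$. Unlinked cells have no resonant pair by \eqref{eq:H}, which gives the third point.

In general, $(\theta,\theta')$ and $(\theta,-\theta')$ have at most one resonant pair between them. Otherwise we could eliminate $\theta'$, and find $1\le n\le2y^2$ with $H(n\theta)\le2y^{22}$. This would give $H(\theta)\le4y^{24}$, which is false.

Now $\sum_{n\le x}|f(n)|^2=\sigma^2x+O(N\eta^2)$ for $x\le N$. A pair other than $(1,1)$ therefore satisfies
\[
|K(a,b)|\le\sum_{n\le N/2}|f(n)|^2\le(1/2+o(1))\sigma^2N.
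\]
For $(1,1)$, with $\alpha=\theta\mp\theta'$, the bound \eqref{eq:smooth} gives
\[
K(1,1)=\sum_{n\le N}|f(n)|^2e(n\alpha)+O(N\eta^2).
\]
If $\alpha\equiv t/N$ with $|t|\le5$, this equals $\sigma^2N\Psi(t)+O(N\eta^2)$ by partial summation. The second point follows, since $(1,1)$ is resonant for two angles of the same cell. If $\|\alpha\|\ge5/N$, comparison with the full geometric series gives
\[
|K(1,1)|\le(0.1+1-\sigma^2+o(1))N\le0.9\,\sigma^2N.
\]
For real $f$, we always have $\|\theta+\theta'\|\ge5/N$, as generic cells are far from $0$ and $1/2$. Since $|\Psi|<1$ on $[\eps,5]$, the last point follows.
\end{proof}

\subsection{Moderate deviations}

Fix $x\in\R$, and define $\rho>0$ by $\rho^2=L+\frac12\log L+\frac12\log(\pi\ell^2/3)+x$. For a fixed interval $I\subset[0,1]$ of positive length, let $E_j(I)$ be the event that $|\tM|>\rho$ at some grid point of $(j+I)/N$.

\begin{lemma}\label{lem:moddev}
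Fix $k\ge1$. The following hold uniformly over distinct generic cells $j_1,\dots,j_k$.
\begin{enumerate}
\item If they are pairwise unlinked, then $\P(\bigcap_iE_{j_i}(I))\sim(|I|e^{-x}/(\ell N))^k$.
\item If their graph of links has $m<k$ components, then $\P(\bigcap_iE_{j_i}([0,1-\eps]))\le N^{-m-c_\eps/2+o(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\begin{enumerate}
\item We first compute in the Gaussian case. Let $X_1,X_2$ be independent centered smooth stationary Gaussian processes, with covariance $1-at^2+o(t^2)$ near zero, of modulus less than one elsewhere. By \cite[Corollary 7.3]{Pi},
\[
\P\Big(\max_I(X_1^2+X_2^2)>u^2\Big)\sim|I|\sqrt{a/\pi}\;ue^{-u^2/2},\qquad u\to\infty.
\]
Let $Z$ be the circular complex Gaussian process with covariance $\Psi(t-t')$. The real and imaginary parts of $\sqrt2e(-t/2)Z(t)$ are independent, with covariance $\sin(\pi t)/(\pi t)$. Taking $a=\pi^2/6$, we get
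\begin{equation}\label{eq:gauss}
\P\Big(\max_I|Z|>\rho'\Big)\sim\frac{|I|e^{-x}}{\ell N}\qquad\text{whenever }\rho'=\rho+O(L^{-2}).
\end{equation}
By Gaussian concentration, $\max_I|Z'|\le L$ with overwhelming probability. So \eqref{eq:gauss} also holds for the maximum over the multiples of $1/G$ in $I$.

\item View the values of $\tM$ at the grid points of the sets $(j_i+I)/N$ as a real martingale of dimension $L^{O(1)}$. Let $\Gamma_0$ be the covariance of the corresponding values of $k$ independent copies of $Z$, and let $\Gamma=\Gamma_0+\eta\,\mathrm{Id}$. On the event of Lemma \ref{lem:ang}, the total conditional covariance lies between $\Gamma-2\eta\,\mathrm{Id}$ and $\Gamma$.

Stop the martingale just before the first prime at which the first bound of that lemma fails, or at which the accumulated covariance ceases to be at most $\Gamma$. Both conditions are predictable, and with overwhelming probability we never stop. Lemma \ref{lem:inv} applies to the stopped martingale, with $\delta_p^2=L^{O(1)}y^{1/20}/p$. In particular, $\sum_{p>y}\delta_p^3\le y^{-1/3}$.

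\item Let $\rho'=\rho+O(L^{-2})$. Let $\vartheta$ be a smooth radial function with values in $[0,1]$, equal to $0$ for $|z|\le\rho'$ and to $1$ for $|z|\ge\rho'+L^{-2}$, whose first three derivatives are $L^{O(1)}$. Take
\[
g((z_\theta))=\prod_{i=1}^k\Big(1-\prod_{\theta\in(j_i+I)/N}(1-\vartheta(z_\theta))\Big).
\]
On the support of $g$, there are for each $i$ a grid point $\theta_i$ and a $G$-th root of unity $\zeta_i$ with $\Re(\bar\zeta_iz_{\theta_i})\ge\rho-1/L$. Hence
\[
\|D^3g\|\le L^{O(1)}e^{-2k\rho^2}\sum_{(\theta_i,\zeta_i)}\exp\Big(2\rho\sum_i\Re(\bar\zeta_iz_{\theta_i})\Big).
\]
This sum has $L^{O(1)}$ terms, and each corresponding vector $v$ has $\langle v,\Gamma v\rangle/2=k\rho^2+o(1)$. The error in Lemma \ref{lem:inv} is thus at most $L^{O(1)}y^{-1/3}e^{-k\rho^2}=o(N^{-k})$.

The Gaussian vectors added to the martingale and to the copies of $Z$ have norm at most $\eta^{1/4}$, with overwhelming probability. Taking $\rho'=\rho\pm2L^{-2}$ and using \eqref{eq:gauss} gives the first assertion.

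\item For the second, choose two cells in one component, and one cell in each other component. Give weight $1/2$ to the first two and weight $1$ to the others. On the event considered, one of $L^{O(1)}$ weighted sums of the variables $\Re(\bar\zeta_i\tM(\theta_i))$ exceeds $m(\rho-1/L)$. By Lemma \ref{lem:ang}, with overwhelming probability each such sum has total conditional variance at most
\[
\frac{m-1}2+\frac{2-c_\eps}4+o(1).
\]
The supermartingale given by \eqref{eq:subg} then bounds the probability by $N^{-m^2/(m-c_\eps/2)+o(1)}$, which is enough.\qedhere
\end{enumerate}
\end{proof}

\subsection{Exceptional angles}

\begin{prop}\label{prop:gumbel}
For the three functions considered, $\P(\max_{\Theta_*}|\tM|\le\rho)\to\exp(-e^{-x})$.
\end{prop}

\begin{proof}
Count the generic cells for which $E_j([0,1-\eps])$ occurs. There are at most $N^{m+o(1)}$ $k$-tuples with $m$ components. By Lemma \ref{lem:moddev}, the $k$-th factorial moment of the count tends to $((1-\eps)e^{-x})^k$, so the count is asymptotically Poisson. The same lemma shows that the expected number of generic cells for which $E_j([1-\eps,1])$ occurs tends to $\eps e^{-x}$. Let $\eps\to0$.
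\end{proof}

\begin{proof}[Proof of Theorem \ref{th:G}]
By Propositions \ref{prop:tree} and \ref{prop:major}, and Lemma \ref{lem:mid} for $h=2^iL^A$, the maximum of $|S|^2$ over the grid points of $[0,\ell]$ outside $\Theta_*$ is $o(NL)$ in probability. On $\Theta_*$, use Proposition \ref{prop:gumbel}. Replacing $M$ by $S$, and the grid by the circle, changes the squared maximum by $o(N)$ in probability.
\end{proof}

\section{Walks with completely multiplicative signs}\label{sec:C}

\subsection{Large square factors}

From now on $f$ is of type (C), $S$ is its walk, and $S^D$ is the walk of $f_D$. We write $o_\P$ for estimates in probability. We have
\[
S(\theta)-S^D(\theta)=\sum_{m\le N/D^2}f_1(m)v(m),\qquad v(m)=\sum_{D<d\le\sqrt{N/m}}e(md^2\theta).
\]

\begin{lemma}\label{lem:weyl}
If $1\le D\le H(\theta)$, then $\|S(\theta)-S^D(\theta)\|_\nu\le\sqrt NL^{C\nu^2}D^{-1/32}$.
\end{lemma}

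\begin{proof}
Since $|v(m)|^2\le N/m$, Lemma \ref{lem:mom} and Cauchy--Schwarz reduce the claim to $\sum_m|v(m)|^2\ll L^CND^{-1/8}$. We may restrict $d$ to a range $(X,2X]$ with $X\ge D$. If $N/X^2>D^{1/4}$, expand the square and sum over $m$ first. By \eqref{eq:v2}, this gives
\[
\sum_m|v(m)|^2\ll\frac NX+\sum_{h\le4X^2}\tau(h)\min(N/X^2,\|h\theta\|^{-1})\ll L^2ND^{-1/8}.
\]
Otherwise, only $m\le D^{1/4}$ occur. Weyl differencing and \eqref{eq:v1} give $|v(m)|^2\ll LN/H(m\theta)\le LNm/D$, which suffices.
\end{proof}

\begin{prop}\label{prop:minor}
If $A$ is a large enough constant, the maximum of $|S|^2$ over the grid points of height larger than $L^A$ is $(1+o_\P(1))NL$.
\end{prop}

\begin{proof}
On $\Theta_*$, take $D=y^{1/100}$. By Lemma \ref{lem:weyl} and \eqref{eq:wop}, $|S-S^D|\le\sqrt N$ there with overwhelming probability. Propositions \ref{prop:tree} and \ref{prop:gumbel} then give $\max_{\Theta_*}|S|^2=(1+o_\P(1))NL$.

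For heights in $(h,2h]$, where $h=2^iL^A\le y^{31}$, take $D=h^{1/6000}$. Lemma \ref{lem:weyl} with a large fixed $\nu$ gives $\P(|S-S^D|>\sqrt N)\le L^Ch^{-3}$ at each point, and these probabilities have total $o(1)$. Proposition \ref{prop:tree} and Lemma \ref{lem:mid}, summed over the $O(L)$ values of $h$, show that $|S|^2=o_\P(NL)$ uniformly at these points.
\end{proof}

Fix such an $A\ge3$. Let $\Theta$ consist of the grid points of height at most $L^A$, together with the fractions with denominator at most $L^A$. It remains to study $\max_\Theta|S|$.

\subsection{Reduction to real characters}

Define $z$ by $\log z=L/\Omega$, where $\Omega=\exp((\log L)^{1/3})$. For a real Dirichlet character $\chi$ of modulus $q\le L^A$, let
\[
F(\chi)=\prod_{p\le z}\Big(1+\frac{f(p)\chi(p)}{\sqrt p}\Big),\qquad U(\chi)=\sum_{m\le N,\ p(m)>z}\frac{f_1(m)\chi(m)}{\sqrt m}.
\]
These two variables are independent, and $u:=\E U(\chi)^2$ does not depend on $\chi$. Their product approximates $\cA(\chi,x)=\sum_{m\le x}f_1(m)\chi(m)/\sqrt m$. Indeed, the sieve bound $\#\{1<m\le X:p(m)>z\}\ll X/\log z$ shows that, for $N/z\le x\le N$,
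\begin{equation}\label{eq:approx}
\E|\cA(\chi,x)-F(\chi)U(\chi)|^2\le\sum_{P(n)\le z}\frac{\mu^2(n)}n\sum_{\substack{x/n<m\le N\\p(m)>z}}\frac1m\ll\sum_{P(n)\le z}\frac{\mu^2(n)}n\Big(1+\frac{\log n}{\log z}\Big)\ll\frac L\Omega.
\end{equation}
For the trivial character, $\E\cA(1,N)^2\sim6L/\pi^2$. It follows that
\begin{equation}\label{eq:u}
u\sim L\prod_{p\le z}(1-1/p)\asymp\Omega.
\end{equation}
We also record that, for a nonprincipal character $\psi$ of modulus $L^{O(1)}$,
\begin{equation}\label{eq:SW}
\sum_{p\le z}\frac{\psi(p)}p=o(\log L),\qquad\sum_{x<p\le x'}\frac{\psi(p)}p\ll e^{-L^{1/3}}\quad(x'\ge x\ge z).
\end{equation}
Both follow from Siegel--Walfisz; in the first, bound the primes below $\exp(L^\eps)$ trivially.

\begin{lemma}\label{lem:U}
Fix $k$. For real characters $\chi_1,\dots,\chi_k$ as above, $\E\prod_iU(\chi_i)^2\le\Omega^{O(1)}$. If they are induced by distinct primitive characters, then $\E\prod_iU(\chi_i)^2=u^k+o(1)$, uniformly.
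\end{lemma}

\begin{proof}
Expand, putting $\psi_{2i-1}=\psi_{2i}=\chi_i$. Only squarefree $m_1,\dots,m_{2k}$ whose product is a square contribute. The sum is thus at most $\prod_{z<p\le N}(1+O(1/p))=\Omega^{O(1)}$.

The terms where a prime divides four of the $m_i$ contribute $O(L^C/z)$. In the others, as in \cite{BNR}, we write $m_i=\prod_{j\ne i}b_{ij}$, where $b_{ij}=b_{ji}$ and $\prod_{i<j}b_{ij}$ is squarefree. The weight of such a term is $\prod_{i<j}\psi_i\psi_j(b_{ij})/b_{ij}$. Dropping the squarefree condition costs another $O(L^C/z)$.

The terms with $b_{ij}=1$ whenever $\psi_i\ne\psi_j$ give $u^k+o(1)$. In any other term, take the first pair with $\psi_i\ne\psi_j$ and $b_{ij}>1$, and sum over the largest prime factor of $b_{ij}$, everything else being fixed. This prime runs over an interval above $z$, so the total is $O(L^Ce^{-L^{1/3}})$ by \eqref{eq:SW}.
\end{proof}

For a primitive real character $\chi$ of conductor $q_\chi$, the trivial one included, define
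\[
W(\chi)=\frac{U(\chi)^2}{q_\chi}\prod_{p\le z}w_p\big(f(p)\chi(p)\big),\qquad w_p(\epsilon)=\max\Big(\Big(1+\frac\epsilon{\sqrt p}\Big)^2,\frac1p\Big).
\]
The second term in the maximum is the larger one only when $\epsilon=-1$ and $p\in\{2,3\}$.

\begin{prop}\label{prop:red}
We have
\[
\max_{q_\chi\le L^A/6}\sqrt{W(\chi)}-o_\P(\sqrt L)\le\frac{\max_\Theta|S|}{\sqrt N}\le\max_{q_\chi\le L^A}\sqrt{W(\chi)}+o_\P(\sqrt L).
\]
\end{prop}

\begin{proof}
Take $D=L^{5A}$ and $N'=N/D^2$. Note that $\#\Theta\ll L^{2A+3}$.
\begin{enumerate}
\item The walk $S^D(\theta)$ is the sum over $d\le D$ of the walks of $f_1$ with length $\lfloor N/d^2\rfloor$ and angle $d^2\theta$. Measured at that length, the height of $d^2\theta$ is at most $H(\theta)$. Proposition \ref{prop:major}, with a larger exponent, gives $\E\max_\Theta|S^D|\ll\sqrt NL^{0.49}\log L$.

\item Write $\theta=r/q+t/N$, with $(r,q)=1$ and $q,|t|\le L^A$, and with $t=0$ for the fractions. Put
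\[
\gamma(r/q)=\frac1q\sum_{d\bmod q}e(d^2r/q),\qquad\Phi(t)=\int_0^1e(tx^2)\,dx.
\]
By partial summation, $v(m)=\gamma(mr/q)\big(\sqrt{N/m}\,\Phi(t)-D\Phi(tm/N')\big)+O(L^{2A})$. By orthogonality of the $f_1(m)$, the error terms contribute $O(\sqrt N)$ to the expected maximum over $\Theta$. Up to them, $(S-S^D)(\theta)/\sqrt N$ equals $\Phi(t)Y(r/q)-\Xi(r/q,t)$, where
\[
Y(r/q)=\sum_{m\le N'}\frac{f_1(m)\gamma(mr/q)}{\sqrt m},\qquad\Xi(r/q,t)=\frac1{\sqrt{N'}}\sum_{m\le N'}f_1(m)\gamma(mr/q)\Phi(tm/N').
\]
We have $|\gamma(mr/q)|^2\le2(m,q)/q$ and $(1+|t|)|\Phi'(t)|\ll1$. So \eqref{eq:sob}, on dyadic ranges of $t$, gives $\E\sup_{|t|\le L^A}|\Xi|^2\le L^{o(1)}/q$. Moreover, $r$ only matters up to squares of units, which leaves at most $2\tau(q)$ classes. Summing over these and over $q$ shows that $\Xi$ is uniformly $o_\P(\sqrt L)$. As $|\Phi|\le\Phi(0)=1$, we conclude that
\[
N^{-1/2}\max_\Theta|S|=\max_{q\le L^A,\ (r,q)=1}|Y(r/q)|+o_\P(\sqrt L).
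\]

\item For a squarefree $m$, write $m=gm'$ with $g=(m,q)$, so that $(m',q)=1$. We claim that
\[
g^{-1/2}\gamma(gm'r/q)=q^{-1/2}\sum_{\chi\in\mathcal X_g}\epsilon_\chi\chi(m'),\qquad|\epsilon_\chi|=1,
\]
where the possibly empty sets $\mathcal X_g$, for $g\mid q$ squarefree, partition the real characters modulo $q$. By the Chinese remainder theorem, it is enough to check this for prime powers. It then follows from the evaluation of Gauss sums. For odd $p\nmid r$ and $j\ge0$, $\gamma(r/p^j)$ is $p^{-j/2}(\frac rp)^j$ times a constant of modulus one. For odd $r$,
\[
\gamma(r/1)=1,\qquad\gamma(r/2)=0,\qquad\gamma(r/2^j)=2^{-j/2}(1+i\chi_{-4}(r))\chi_8(r)^j\quad(j\ge2).
\]
Thus $Y(r/q)=q^{-1/2}\sum_g\sum_{\chi\in\mathcal X_g}\epsilon_\chi f(g)\cA(\chi,N'/g)$. Replace each $\cA(\chi,N'/g)$ by $B(\chi):=F(\chi)U(\chi)$. By \eqref{eq:approx}, the square of the largest error has expectation
\[
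\ll\frac L\Omega\sum_{q\le L^A}\frac{\tau(q)^2}q=o(L).
\]

\item At most one character matters for each $q$. First, $\E|B(\chi)|\le\sqrt u=L^{o(1)}$, so the moduli $q\le L^{1/4}$ contribute $o_\P(\sqrt L)$. For larger $q$, the terms other than the largest have total size at most
\[
q^{-1/2}\sum_{\chi\ne\chi'}|B(\chi)B(\chi')|^{1/2}.
\]
By Lemma \ref{lem:U} and \eqref{eq:SW},
\[
\E B(\chi)^2B(\chi')^2\ll u^2(\log z)^2\exp\Big(4\sum_{p\le z}\frac{\chi\chi'(p)}p\Big)=L^{2+o(1)}.
\]
The fourth moments of these total sizes therefore add up to at most $\sum_{q>L^{1/4}}L^{2+o(1)}/q^2=o(L^2)$. Hence $N^{-1/2}\max_\Theta|S|$ is, up to $o_\P(\sqrt L)$, the maximum of $|B(\chi)|/\sqrt q$ over all real characters of modulus $q\le L^A$.

\item Suppose that $\chi$ modulo $q$ is induced by the primitive character $\chi^*$. Each prime dividing $q$ but not $q_{\chi^*}$ removes an Euler factor from $F^2$, and contributes at most $1/p$ to $q_{\chi^*}/q$. Hence $B(\chi)^2/q\le W(\chi^*)$, with equality for a suitable choice of $q/q_{\chi^*}\in\{1,2,3,6\}$.\qedhere
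\end{enumerate}
\end{proof}

\subsection{Moderate deviations}

All characters $\chi,\chi_i$ are now real and primitive, with conductor at most $L^A$. We use the following result of Granville and Soundararajan \cite[Proposition 2.2]{GS}. For each $\delta>0$ there is $B\ge2$ such that all but $O(Q^\delta)$ nontrivial primitive characters $\psi$ of conductor at most $Q$ satisfy
\[
L(1,\psi)=(1+o(1))\prod_{p\le(\log Q)^B}\Big(1-\frac{\psi(p)}p\Big)^{-1},
\]
uniformly as $Q\to\infty$. Take $Q=L^{2A}$, $\delta=1/(2A)$ and $z_0=(\log Q)^B$, so that there are $O(L)$ exceptions. Call $(\chi_1,\dots,\chi_k)$ \emph{good} if the $\chi_i$ are distinct and no product $\chi_i\chi_j$ is induced by an exceptional character. By \eqref{eq:SW}, a good tuple satisfies
\begin{equation}\label{eq:good}
\sum_{z_0<p\le z}\frac{\chi_i\chi_j(p)}p=o(1),\qquad i\ne j.
\end{equation}
Fix $\lambda>0$. Let $s=2\sqrt{\log L}$, and let $\mathfrak n$ be the Gaussian density with mean $2\log L$ and variance $s^2$.

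\begin{lemma}\label{lem:llt}
The following estimates hold uniformly.
\begin{enumerate}
\item For fixed $k$ and good tuples,
\[
\P\big(W(\chi_i)>\lambda L\text{ for all }i\big)=\frac{\E\prod_iW(\chi_i)}{(\lambda L)^k}\Big(\prod_i\mathfrak n(\log q_{\chi_i})+o(s^{-k})\Big).
\]
\item For every $\chi$,
\[
\P(W(\chi)>\lambda L)\ll\frac1{sq_\chi}\exp\Big(-\frac{|\log q_\chi-2\log L|}s\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\begin{enumerate}
\item Let $\widetilde\P$ have density proportional to $\prod_iW(\chi_i)$. Put $\phi(x)=e^{-x}\mathbf 1_{x>0}$ and $\xi_i=\sum_{p\le z}\log w_p(f(p)\chi_i(p))$. The probability in the first assertion equals
\[
\frac{\E\prod_iW(\chi_i)}{(\lambda L)^k}\;\widetilde\E\prod_i\phi\big(\xi_i+2\log|U(\chi_i)|-\log(\lambda Lq_{\chi_i})\big).
\]
Under $\widetilde\P$, the $f(p)$ with $p\le z$ are independent of each other and of the $U(\chi_i)$, and
\[
\widetilde\E f(p)=2p^{-1/2}\sum_j\chi_j(p)+O(p^{-3/2}).
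\]
For $J\ge1$, Lemma \ref{lem:U} shows that each of the events $|U(\chi_i)|>J$ and $|U(\chi_i)|<1/J$ has $\widetilde\P$-probability at most $J^{-2}\Omega^{O(1)}$. Thus $\log|U(\chi_i)|=o(s)$ with $\widetilde\P$-probability tending to one.

\item We have $\log w_p(\epsilon)=2\epsilon p^{-1/2}-\epsilon^2/p+O(p^{-3/2})$, and $\sum_{p\le z}1/p=\log L+o(s)$. The primes below $z_0$, or dividing a conductor, have reciprocal sum $o(s)$. So \eqref{eq:good} gives
\[
\widetilde\E\xi_i=3\log L+o(s),\qquad\widetilde{\operatorname{Cov}}(\xi_i,\xi_j)=s^2(\mathbf 1_{i=j}+o(1)).
\]
The summands are bounded, so $\xi=(\xi_i)$ satisfies the central limit theorem.

We need its local version. For $t\in\R^k$, the $p$-th summand of $\langle t,\xi\rangle$ takes two values, whose difference is $\log(w_p(1)/w_p(-1))\sum_it_i\chi_i(p)$. For large $p$, each has probability at least $1/3$. On any fixed compact set of $t$, we deduce, for some $p_0$ and large $N$,
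\[
|\widetilde\E e^{i\langle t,\xi\rangle}|\le\exp\Big(-c\sum_{p_0<p\le z}\frac{(\sum_it_i\chi_i(p))^2}p\Big)\le e^{-cs^2|t|^2}.
\]
Fourier inversion and dominated convergence give, uniformly in $x\in\R^k$,
\[
(2\pi s^2)^{k/2}\,\widetilde\E h(\xi-x)=e^{-|x-\widetilde\E\xi|^2/2s^2}\int h+o(1)
\]
for each continuous integrable $h$ with compactly supported Fourier transform. By the usual smoothing argument \cite{St}, this extends to indicators of boxes. Since it is uniform in $x$, it then extends to $h=\phi^{\otimes k}$, which has integral one. Conditioning on the $U(\chi_i)$ gives the first assertion.

\item For the second, tilt instead by $W(\chi)^a$, where $a=1+\delta$ and $\delta=\pm1/s$. The bound on the characteristic function still holds. It shows that $\xi_1$ falls in any interval of length one with probability $O(1/s)$. Therefore $\P(W>\lambda L)\ll s^{-1}L^{-a}\E W^a$.

By H\"older's inequality and Lemma \ref{lem:U}, $\E|U|^{2a}\ll u\,\Omega^{O(1/s)}\ll u$. Also,
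\[
\prod_{p\le z}\E\,w_p(f(p)\chi(p))^a\ll(\log z)^{a(2a-1)}\ll L^{3\delta}\log z.
\]
By \eqref{eq:u}, we get $\P(W>\lambda L)\ll(sq_\chi)^{-1}(L^2/q_\chi)^\delta$. Choose the better sign of $\delta$.\qedhere
\end{enumerate}
\end{proof}

\subsection{End of the proof}

\begin{prop}\label{prop:frechet}
For $L^A/6\le Q'\le L^A$, we have $\P(\max_{q_\chi\le Q'}W(\chi)\le\lambda L)\to e^{-\kappa/\lambda}$.
\end{prop}

\begin{proof}
Fix $T>0$, and consider the window $|\log q_\chi-2\log L|\le Ts$. There are at most two real primitive characters of each conductor. By Lemma \ref{lem:llt}, the probability that $W(\chi)>\lambda L$ for some $\chi$ outside the window is $O(e^{-T})$.

Let $\mathcal N$ count the $\chi$ in the window with $W(\chi)>\lambda L$, and let $\pi_T$ be the standard Gaussian measure of $[-T,T]$. We show that the $k$-th factorial moment of $\mathcal N$ tends to $(\kappa\pi_T/\lambda)^k$. Then $\mathcal N$ is asymptotically Poisson, and letting $T\to\infty$ concludes.
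\begin{enumerate}
\item Write $w_p(\pm1)=\bar w_p(1\pm b_p)$, so that $0<b_p\le2/\sqrt p$ and $b_p^2=4/p+O(p^{-2})$. For $\chi$ in the window, put
\[
a_\chi=\frac{\E W(\chi)}{\lambda L}\,\mathfrak n(\log q_\chi),\qquad c_\chi=\prod_{p\le z_0}\big(1+b_pf(p)\chi(p)\big).
\]
For distinct characters, Lemma \ref{lem:U} gives
\[
\frac{\E\prod_iW(\chi_i)}{\prod_i\E W(\chi_i)}\sim\prod_{p\le z}\E\prod_i\big(1+b_pf(p)\chi_i(p)\big),
\]
and the $p$-th factor is $1+\frac4p\sum_{i<j}\chi_i\chi_j(p)+O(p^{-2})$. By \eqref{eq:good} and Lemma \ref{lem:llt}, a good tuple thus contributes $(1+o(1))\,\E\prod_ia_{\chi_i}c_{\chi_i}$ to the factorial moment.

The conductors in the window are $L^{2+o(1)}$, so at most $L^{2k-1+o(1)}$ tuples are not good. For each of them, $\E\prod_ia_{\chi_i}c_{\chi_i}\le L^{-2k+o(1)}$. Its contribution to the factorial moment obeys the same bound, by Markov's inequality and \eqref{eq:SW}. Hence the factorial moment equals
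\begin{equation}\label{eq:fact}
(1+o(1))\,\E\Big(\sum_\chi a_\chi c_\chi\Big)^k+o(1).
\end{equation}

\item For $p\ge5$, we have $\bar w_p=1+1/p$. Let $\beta(q)=\prod_{p\mid q}\bar w_p^{-1}$. By \eqref{eq:u},
\[
\E W(\chi)=\kappa_NL\,\frac{\beta(q_\chi)}{q_\chi},\qquad\text{where }\kappa_N\to\prod_p(1-1/p)\bar w_p
\]
and $\kappa_N$ does not depend on $\chi$.

The real primitive characters are the $\chi_0\,(\frac\cdot m)$, where $m$ is odd and squarefree, and $\chi_0$ is one of four characters with conductors $1,4,8,8$. Write $\mu^2\beta=1*h$, so that $\sum_d|h(d)|d^{-2/3}<\infty$. For squarefree $n>1$, the map $m\mapsto(\frac nm)$ on odd integers is a nonprincipal character modulo $4n$. It follows that, for squarefree $n\ge1$,
\[
\sum_{q_\chi\le X}\beta(q_\chi)\chi(n)=\mathbf 1_{n=1}\,X\prod_p\Big(1-\frac1p\Big)\Big(1+\frac1{p\bar w_p}\Big)+O(nX^{2/3}).
\]
The factor at $2$ has this form because $\frac14+\frac18+\frac18=\frac12$. Since $\bar w_2=1+1/\sqrt2$ and $\bar w_3=5/6+1/\sqrt3$, the two Euler products multiply to
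\[
\prod_p(1-1/p)^2(\bar w_p+1/p)=\kappa.
\]
By partial summation, $\sum_\chi a_\chi\to\kappa\pi_T/\lambda$, and $\sum_\chi a_\chi\chi(n)\ll\min(1,nL^{-1/2})$ for squarefree $n>1$.

\item Expand $c_\chi$ and apply Lemma \ref{lem:mom} to $f_1$. Using $\min(1,n^2/L)\le(n^2/L)^{1/\log z_0}$, we get, for fixed $\nu$,
\[
\Big\|\sum_\chi a_\chi(c_\chi-1)\Big\|_\nu^2\ll L^{-1/\log z_0}\prod_{p\le z_0}\Big(1+\frac{C\nu}p\Big).
\]
This tends to zero, because $\log z_0\ll\log\log L$. So \eqref{eq:fact} tends to $(\kappa\pi_T/\lambda)^k$.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:C}]
By Bernstein's inequality and Proposition \ref{prop:minor},
\[
\frac{\max_\theta|S(\theta)|^2}{NL}=(1+o_\P(1))\max\Big(1,\frac{\max_\Theta|S|^2}{NL}\Big).
\]
By Propositions \ref{prop:red} and \ref{prop:frechet}, the last ratio converges in law to a variable with distribution function $e^{-\kappa/\lambda}$ on $(0,\infty)$. This is the theorem.
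\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BNR} J. Benatar, A. Nishry and B. Rodgers. Moments of polynomials with random multiplicative coefficients. \emph{Mathematika} 68, 2022. arXiv:2012.15507.
\bibitem{Bo} E. Bolthausen. Exact convergence rates in some martingale central limit theorems. \emph{Ann. Probab.} 10, 1982.
\bibitem{Ch} S. Chatterjee. A simple invariance theorem. arXiv:math/0508213.
\bibitem{GS} A. Granville and K. Soundararajan. The distribution of values of $L(1,\chi_d)$. \emph{Geom. Funct. Anal.} 13, 2003.
\bibitem{Hal} G. Hal\'asz. On a result of Salem and Zygmund concerning random polynomials. \emph{Studia Sci. Math. Hungar.} 8, 1973.
\bibitem{Hardy} S. Hardy. Bounds for exponential sums with random multiplicative coefficients. arXiv:2401.16256.
\bibitem{Harper} A. J. Harper. On the limit distributions of some sums of a random multiplicative function. \emph{J. Reine Angew. Math.} 678, 2013.
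\bibitem{IK} H. Iwaniec and E. Kowalski. \emph{Analytic Number Theory}. AMS, 2004.
\bibitem{NV} R. Normand and B. Vir\'ag. Random walks veering left. arXiv:1212.6090.
\bibitem{Pi} V. I. Piterbarg. \emph{Asymptotic Methods in the Theory of Gaussian Processes and Fields}. AMS, 1996.
\bibitem{Rio} E. Rio. Moment inequalities for sums of dependent random variables under projective conditions. \emph{J. Theoret. Probab.} 22, 2009.
\bibitem{SZ} R. Salem and A. Zygmund. Some properties of trigonometric series whose terms have random signs. \emph{Acta Math.} 91, 1954.
\bibitem{SV} A. Sen and B. Vir\'ag. The top eigenvalue of the random Toeplitz matrix and the sine kernel. \emph{Ann. Probab.} 41, 2013.
\bibitem{SX} K. Soundararajan and M. W. Xu. Central limit theorems for random multiplicative functions. \emph{J. Anal. Math.} 151, 2023.
\bibitem{St} C. Stone. A local limit theorem for nonlattice multi-dimensional distribution functions. \emph{Ann. Math. Statist.} 36, 1965.
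\bibitem{Te} G. Tenenbaum. \emph{Introduction to Analytic and Probabilistic Number Theory}, third edition. AMS, 2015.
\end{thebibliography}

\end{document}
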